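\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\restated}{}
\newtheorem*{namedthm}{\restated}
\newenvironment{named}[1]{\renewcommand{\restated}{#1}\begin{namedthm}}{\end{namedthm}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbb H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BFB}{\mathbf B}
\newcommand{\BFI}{\mathbf I}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\bs}{\backslash}
\newcommand{\gimm}{g_{\mathrm{imm}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pty}{par}
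\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Immersed surfaces and stability]{Geodesics bounding immersed surfaces, and stability of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a primitive closed geodesic in a closed hyperbolic surface bounds an immersed surface if and only if it is homologically trivial and has an even number of self-intersections. We count these geodesics, and show that for most of them the least genus of such a surface is asymptotic to the commutator length. The genus is made small by gluing geodesic segments to their inverses. Applying the same idea to finite covers, we prove that surface groups are stable in permutations.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma=\Gamma\bs\BH^2$ be a closed, connected, oriented hyperbolic surface of genus $g_\Sigma$. This paper is about compact surfaces immersed in $\Sigma$: which geodesics they bound, how large they have to be, and when they can be made smaller.

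Katsuda--Sunada \cite{KS88} and Phillips--Sarnak \cite{PS} showed that the number of homologically trivial oriented closed geodesics of length at most $L$ is asymptotic to
\begin{equation}\label{eq homology}
(g_\Sigma-1)^{g_\Sigma}\cdot\frac{e^L}{L^{g_\Sigma+1}}.
\end{equation}
Each such geodesic $\gamma$ bounds a surface mapped continuously to $\Sigma$, and the least possible genus is the commutator length $\cl(\gamma)$. Let $\BFB_g(L)$ be the set of geodesics of length at most $L$ with $\cl(\gamma)=g$. Erlandsson and Souto \cite{ES} proved that, for fixed $g$, its cardinality is asymptotic to an explicit multiple of $L^{6g-4}e^{L/2}$. Chakraborty, Choi and Nag \cite{CCN} have since found the corresponding order of growth in all non-elementary hyperbolic groups.

Less is known about immersions. We say that $\gamma$ \emph{bounds an immersed surface} if there is an orientation preserving immersion into $\Sigma$ of a compact oriented surface whose boundary is connected and parametrizes $\gamma$. By \cite[Theorem 1.2]{ES}, the proportion of $\BFB_g(L)$ bounding an immersed surface of genus $g$ tends to $2^{2-4g}$. Calegari's Immersion Theorem \cite[Theorem 4.79]{scl} says that every homologically trivial geodesic bounds an immersed surface \emph{virtually}, meaning that the boundary may be disconnected and cover $\gamma$ many times. Our first main result determines when no covering is needed. Recall that $\Gamma$ lifts to $\SL_2\BR$ and that all lifts agree on $[\Gamma,\Gamma]$, so that a homologically trivial geodesic has a well-defined trace.

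\begin{thm}\label{thm which}
For a closed geodesic $\gamma$ in $\Sigma$ the following are equivalent:
\begin{enumerate}
\item $\gamma$ bounds an immersed surface.
\item $\gamma$ is homologically trivial and has negative trace.
\end{enumerate}
If $\gamma$ is primitive, they are also equivalent to:
\begin{enumerate}
\item[(3)] $\gamma$ is homologically trivial and has an even number of self-intersections.
\end{enumerate}
When they hold, the surface can be chosen of genus at most $C\cdot\ell(\gamma)$, where $C$ depends only on $\Sigma$.
\end{thm}

This allows us to count the set $\BFI(L)$ of geodesics of length at most $L$ which bound an immersed surface.

\begin{thm}\label{thm count}
As $L\to\infty$ we have, for every fixed $g\ge1$,
$$|\BFI(L)|\sim\frac{(g_\Sigma-1)^{g_\Sigma}}2\cdot\frac{e^L}{L^{g_\Sigma+1}}\qquad\text{and}\qquad|\BFI(L)\cap\BFB_g(L)|\sim\frac12|\BFB_g(L)|.$$
\end{thm}

Let $\gimm(\gamma)$ be the least genus of an immersed surface bounded by $\gamma$. The result of Erlandsson and Souto shows that $\gimm(\gamma)$ often differs from $\cl(\gamma)$. For a typical geodesic, however, the two are asymptotically equal.

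\begin{thm}\label{thm typical}
There is $A>0$ such that, as $L\to\infty$, a proportion tending to $1$ of the geodesics $\gamma\in\BFI(L)$ satisfies
$$\Big(1-A\frac{\log\log L}{\log L}\Big)\frac L{4\log L}\le\cl(\gamma)\le\gimm(\gamma)\le\Big(1+A\frac{\log\log L}{\log L}\Big)\frac L{4\log L}.$$
\end{thm}

The order of magnitude $L/\log L$ was found by Calegari and Maher \cite{CM} for the commutator length of random words in hyperbolic groups. The point of Theorem \ref{thm typical} is that asking for an immersion does not even change the constant.

The surfaces in Theorem \ref{thm typical} are small because the pieces of $\gamma$ can be glued to their inverses. This mechanism also applies to closed immersed surfaces, that is, to finite covers of $\Sigma$. A cover of degree $n$ is a solution of the surface relation in the symmetric group $S_n$. Write $d_n(A,B)$ for the proportion of points at which two permutations $A,B\in S_n$ differ. Our second main result says that $\Gamma$ is \emph{stable in permutations}.

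\begin{thm}\label{thm stable}
For all $g\ge2$ and $\epsilon>0$ there is $\delta>0$ such that the following holds for every $n$. If $A_1,B_1,\dots,A_g,B_g\in S_n$ satisfy
$$d_n\big([A_1,B_1]\cdots[A_g,B_g],\,1\big)\le\delta,$$
then there are $A_1',B_1',\dots,A_g',B_g'\in S_n$ with $[A_1',B_1']\cdots[A_g',B_g']=1$ and with $d_n(A_i,A_i')\le\epsilon$ and $d_n(B_i,B_i')\le\epsilon$ for all $i$.
\end{thm}

The case $g=1$ is due to Arzhantseva and P\u aunescu \cite{AP}, and virtually free groups are stable by Lazarovich and Levit \cite{LL}. Becker and Lubotzky \cite{BL} showed that infinite residually finite groups with property (T) are not stable. They introduced the weaker notion of \emph{flexible} stability, in which one may add $\epsilon n$ points, and discussed both notions for surface groups. Lazarovich, Levit and Minsky \cite{LLM} proved that surface groups are flexibly stable, and left open whether they are stable. Theorem \ref{thm stable} answers this question. Their results are an ingredient of our proof, and also of the linear bound in Theorem \ref{thm which}.

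We now outline the arguments. For Theorem \ref{thm which} we compute the group generated by geodesics modulo boundaries of immersed surfaces. Immersed pairs of pants give many relations, and they are recognized by the signs of three traces. Since $\tr(x^{-1}y)$ is the restriction of a bilinear form, the computation comes down to linear algebra.

For Theorem \ref{thm typical} we cut $\gamma$ into pieces of length about $\log L$. Almost every piece has a partner running just to its left in the opposite direction. Gluing partners gives an immersed surface bounded by $\gamma$ and by some much shorter curves, and the latter can be filled at little cost.

For Theorem \ref{thm stable} we have to give back the points added in \cite{LLM}, that is, to remove sheets from a cover while changing it little. We triangulate the cover with very few vertices, remove a small family of triangles in which every side occurs as often as its inverse, and glue the free sides to each other. The degree drops. The branching we create is confined to the few vertices, so repairing it costs less than we have gained.

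\begin{rem}
The group in the first argument is modelled on the good pants homology of Kahn--Markovic \cite{KM15} and the panted cobordism group of Liu--Markovic \cite{LM}, where a similar $\BZ/2$ appears. The parity invariant is Johnson's \cite{Johnson}. Pairing pieces of logarithmic length is an idea of \cite{CM,CW}, and deducing a pairing from mixing and Hall's theorem comes from \cite{KM12}. Delaunay decompositions of branched covers are used in \cite{LLM}, and our balanced families of triangles imitate Haken's normal surface theory.
\end{rem}

\subsection*{Section-by-section summary}
Theorem \ref{thm which} is proved in Section \ref{sec fillings} and Theorem \ref{thm count} in Section \ref{sec count}. In Section \ref{sec bridges} we glue a geodesic to itself, and in Section \ref{sec typical} we deduce Theorem \ref{thm typical}. Section \ref{sec stable}, which can be read on its own, contains the proof of Theorem \ref{thm stable}. We end with some comments in Section \ref{sec comments}.

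\subsection*{Notation}
Closed geodesics are oriented and need not be primitive, so they correspond to the non-trivial conjugacy classes in $\Gamma$. A \emph{multicurve} $c$ is a finite sum of closed geodesics, $\ell(c)$ is its length, and $\bar c$ is $c$ with all orientations reversed. We identify $T^1\BH^2$ with $G=\PSL_2\BR$, the identity being the upward vector at $i$ in the upper half-plane. The geodesic flow is then right multiplication by $a_t=\diag(e^{t/2},e^{-t/2})$.

The letter $C$ stands for a constant which depends only on $\Sigma$ and may change from line to line. We fix $o\in\BH^2$, and recall that at most $Ce^t$ elements $x\in\Gamma$ satisfy $d(o,xo)\le t$.

\section{Immersed fillings}\label{sec fillings}

An \emph{immersed filling} of a multicurve $c$ is a compact oriented surface $R$, possibly disconnected, with an orientation preserving immersion into $\Sigma$ under which the components of $\partial R$ parametrize the terms of $c$. We write $\partial R=c$. With the pulled-back metric, $R$ is hyperbolic with geodesic boundary and has area $2\pi|\chi(R)|$. If we glue a boundary component parametrizing $\gamma$ to one parametrizing $\bar\gamma$, the result is again immersed.

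\subsection*{Completing to a cover}
We use the following quantitative form of a theorem of Scott \cite{Scott}; see also Patel \cite{Patel}.

\begin{thm}[{\cite[Theorem 1.2]{LLM}}]\label{thm lerf}
Let $R$ be a compact subsurface, with locally convex boundary, of a cover of $\Sigma$. Then $R$ embeds in a finite cover $Q$ of $\Sigma$, compatibly with the projections, in such a way that $\area(Q\setminus R)\le C\,\ell(\partial R)$.
\end{thm}

\begin{lem}\label{lem complement}
If a multicurve $c$ has an immersed filling, then both $c$ and $\bar c$ have immersed fillings of area at most $C\,\ell(c)$. Moreover, $\gamma+\bar\gamma$ has an immersed filling for every closed geodesic $\gamma$.
\end{lem}
\begin{proof}
Let $R$ be a component of a filling of $c$. Attaching funnels to $R$ gives a cover of $\Sigma$, so Theorem \ref{thm lerf} applies, and the closure of $Q\setminus R$ fills $\overline{\partial R}$. Doing this for all components we get a filling of $\bar c$ of area at most $C\,\ell(c)$. Doing it once more we get such a filling of $c$. For the last claim, apply the theorem to a collar of the core geodesic of $\langle\gamma\rangle\bs\BH^2$ and cut $Q$ along that geodesic.
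\end{proof}

\subsection*{Parity}
Fix a lift of $\Gamma$ to $\SL_2\BR$. The double cover $\Gamma\bs\SL_2\BR\to T^1\Sigma$ defines a homomorphism $q:H_1(T^1\Sigma;\BZ)\to\{\pm1\}$ which takes the value $-1$ on the class $\mathfrak f$ of the fibre. For an immersed closed curve $c$, let $\vec c$ be the homology class of its tangent lift, and define its \emph{parity} by
$$\pty(c)=-q(\vec c\,).$$
The parity of a collection of curves is the product of their parities. Reversing $c$ changes $\vec c$ to $-\vec c$, so parity does not depend on the orientation. If $\gamma\in\Gamma$ has translation length $t$, then $\gamma x=\pm xa_t$ for some $x\in\SL_2\BR$, and the sign is that of $\tr\gamma$. Hence the closed geodesic $\gamma$ has parity $1$ exactly when $\tr\gamma<0$.

\begin{lem}\label{lem parity}
If $P$ is a compact oriented surface immersed in $\Sigma$, then $\pty(\partial P)=1$. If $\gamma$ is a primitive, homologically trivial closed geodesic with $k$ self-intersections, then $\pty(\gamma)=(-1)^k$.
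\end{lem}
\begin{proof}
By the Poincar\'e--Hopf theorem, the tangent lifts of the components of $\partial P$ add up to $\chi(P)\,\mathfrak f$. The number of these components is congruent to $\chi(P)$ modulo $2$, and the first claim follows.

For the second, perturb $\gamma$ so that it has $k$ transverse double points, and smooth each of them according to the orientation. This preserves $\vec\gamma$ and produces disjoint simple curves $c_1,\dots,c_m$ with $m\equiv k+1$ modulo $2$. Their union is trivial in homology modulo $2$, so it is the boundary of a subsurface. By the first claim, $\pty(\gamma)=(-1)^{m+1}\prod_j\pty(c_j)=(-1)^k$.
\end{proof}

\subsection*{The cobordism group}
Let $\Omega$ be the free abelian group on the set of closed geodesics, modulo the subgroup generated by the boundaries of immersed fillings. We write $[c]$ for the class of a multicurve, and $[a]$ for the class of the geodesic determined by $a\in\Gamma\setminus\{1\}$. By Lemma \ref{lem complement} we have $[a^{-1}]=-[a]$, and by Lemma \ref{lem parity} parity is a homomorphism $\Omega\to\{\pm1\}$.

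\begin{lem}\label{lem zero bounds}
A multicurve $c$ with $[c]=0$ has an immersed filling.
\end{lem}
\begin{proof}
We have $c+\partial R_1=\partial R_2$ for some immersed fillings $R_1$ and $R_2$. Glue to $R_2$ a filling of $\overline{\partial R_1}$, which exists by Lemma \ref{lem complement}.
\end{proof}

\begin{prop}\label{prop cobordism}
There is $\zeta\in\Omega$ with $\pty(\zeta)=-1$ such that every homologically trivial multicurve has class $0$ or $\zeta$.
\end{prop}
\begin{proof}
For distinct $x,y,z\in\Gamma$ set
$$\omega(x,y,z)=[x^{-1}y]+[y^{-1}z]+[z^{-1}x].$$
This function is alternating and invariant under left translation, and for any fourth element $t$ it satisfies
\begin{equation}\label{eq cocycle}
\omega(x,y,z)=\omega(t,y,z)+\omega(x,t,z)+\omega(x,y,t).
\end{equation}
On $2\times2$ real matrices consider the symmetric bilinear form
$$\langle x,y\rangle=x_{11}y_{22}+x_{22}y_{11}-x_{12}y_{21}-x_{21}y_{12}.$$
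It is invariant under left and right multiplication by $\SL_2\BR$, and equals $\tr(x^{-1}y)$ when $\det x=1$. Call a triple \emph{positive} or \emph{negative} according to the sign of $\langle x,y\rangle\langle y,z\rangle\langle z,x\rangle$. This does not depend on the signs of the three matrices, so we may change those freely. Call a triple \emph{collinear} if it lies in a left coset of a cyclic subgroup. We need two facts.

First, if $a,b,ab$ are hyperbolic and $\tr(a)\tr(b)\tr(ab)<0$, then the convex core of $\langle a,b\rangle\bs\BH^2$ is a pair of pants bounded by $a$, $b$ and $(ab)^{-1}$, or by their inverses \cite[\S4.3]{Goldman}. Hence \emph{$\omega$ vanishes on negative triples.}

Second, \emph{every open cone of matrices which contains a matrix of rank one contains infinitely many elements of $\pm\Gamma$.} Indeed, the normalized powers of a hyperbolic element converge, up to sign, to a rank one matrix whose image and kernel are its attracting and repelling fixed points. Such pairs of fixed points are dense.

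\medskip
\noindent\emph{Step 1. For fixed $y\ne z$, the value $\omega(x,y,z)$ is the same for all $x$ such that $(x,y,z)$ is positive and not collinear.}

Multiplying all matrices on the left and right by fixed elements of $\SL_2\BR$, which preserves both facts, we may assume that $y=\diag(\mu,\mu^{-1})$ and $z=\diag(\mu^{-1},\mu)$ with $\mu>1$. The elements $x$ in question are then, up to sign, the non-diagonal ones in the open cone
$$U=\{x:\langle x,y\rangle>0,\ \langle x,z\rangle>0\}.$$
If $x,t\in U$ and $\langle x,t\rangle<0$, then $(x,t,z)$ and $(x,y,t)$ are negative, and \eqref{eq cocycle} gives $\omega(x,y,z)=\omega(t,y,z)$.

Suppose that $x,x'\in U$ have $x_{21}>0$ and $x'_{21}>0$. For small $s>0$ the rank one matrix $\left(\begin{smallmatrix}s&1\\s^2&s\end{smallmatrix}\right)$ lies in $U$ and pairs negatively with both $x$ and $x'$. By the second fact so does some $t\in\pm\Gamma$, and hence $\omega(x,y,z)=\omega(x',y,z)$. Changing the signs of the off-diagonal entries, or transposing, we reach the same conclusion whenever $x$ and $x'$ have the same non-zero sign in one of the two off-diagonal positions. Finally, all four combinations of off-diagonal signs occur in $U$, because $U$ contains the rank one matrices $\left(\begin{smallmatrix}1&s\\s'&ss'\end{smallmatrix}\right)$ for all small $s,s'$. This proves Step 1.

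\medskip
\noindent\emph{Step 2. The value in Step 1 is an element $\zeta$ independent of $y$ and $z$, and $2\zeta=0$.}

By left invariance the value has the form $\zeta(y^{-1}z)$, and since $\omega$ is alternating we have $\zeta(a^{-1})=-\zeta(a)$. If $a$ and $b$ do not commute and $\tr(a)\tr(b)\tr(ab)>0$, then
$$\zeta(b)=\omega(1,a,ab)=\omega(ab,1,a)=\zeta(a).$$
Now let $a,a'\ne1$ be arbitrary, with signs chosen so that their eigenvalues are positive. Let $v$ be an eigenvector of $a$. Since $a'v$ is not a negative multiple of $v$, some linear form $w$ is positive on $v$, $av$ and $a'v$. The rank one matrix $m=v\otimes w$ then has $\tr(m)$, $\tr(am)$ and $\tr(a'm)$ all positive. After a small perturbation of $v$ and $w$ it commutes with neither $a$ nor $a'$. By the second fact some $b\in\pm\Gamma$ has these same properties, and so $\zeta(a)=\zeta(b)=\zeta(a')$. Taking $a'=a^{-1}$ gives $2\zeta=0$.

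\medskip
\noindent\emph{Step 3. Conclusion.} We have shown that $\omega$ takes values in the subgroup $\{0,\zeta\}$ on non-collinear triples. The same holds for a collinear triple, by \eqref{eq cocycle} with $t$ outside the maximal cyclic coset containing it. Since $\omega(1,a,ab)=[a]+[b]-[ab]$, the map $a\mapsto[a]$, extended by $1\mapsto0$, is a homomorphism $\Gamma\to\Omega/\{0,\zeta\}$. It factors through $H_1(\Sigma;\BZ)$, so homologically trivial multicurves have class $0$ or $\zeta$. Finally, $\zeta=[a]+[b]-[ab]$ for some $a,b$ with $\tr(a)\tr(b)\tr(ab)>0$, and hence $\pty(\zeta)=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm which}]
Lemma \ref{lem parity} shows that (1) implies (2), and that (2) and (3) are equivalent for primitive $\gamma$. If (2) holds then $\pty(\gamma)=1$, so $[\gamma]=0$ by Proposition \ref{prop cobordism}. By Lemmas \ref{lem zero bounds} and \ref{lem complement}, $\gamma$ has an immersed filling of area at most $C\,\ell(\gamma)$. The component containing the boundary is the required surface.
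\end{proof}

\section{Counting geodesics which bound}\label{sec count}

In this section we prove the two statements of Theorem \ref{thm count}.

\subsection*{All genera}
The projection to $\Sigma$ and the map $q$ give a surjection
$$H_1(T^1\Sigma;\BZ)\to H=H_1(\Sigma;\BZ)\times\{\pm1\}.$$
By Theorem \ref{thm which}, $\gamma$ bounds an immersed surface exactly when $\vec\gamma$ maps to $(0,-1)$. Katsuda and Sunada \cite{KS90} proved that, for any quotient $H$ of $H_1(T^1\Sigma;\BZ)$, the number of primitive closed orbits of length at most $L$ in a given class of $H$ has an asymptotic which is independent of the class. Their theorem concerns weakly mixing Anosov flows with vanishing winding cycle, of which the geodesic flow is an example. The classes $(0,1)$ and $(0,-1)$ therefore each account for half of \eqref{eq homology}. Non-primitive geodesics are negligible, and the first statement follows.

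\subsection*{Fixed genus}
By \cite[\S7]{ES}, outside of negligible sets the geodesics $\gamma$ with $\cl(\gamma)=g$ correspond bijectively to isomorphism classes of pairs $(X,\phi)$ of the following kind. The graph $X$ is a trivalent fat graph of genus $g$ with one boundary component, and $\phi:X\to\Sigma$ maps its edges to long geodesic segments meeting at angles $2\pi/3$. The geodesic $\gamma$ is homotopic to $\phi(\partial X)$, and $\ell(\gamma)$ is twice the length of $\phi$, minus a constant, plus $o(1)$.

Call a vertex \emph{negative} if $\phi$ reverses its cyclic order. Apply \cite[Theorem 8.1]{ES} to each of the fat graphs obtained from $X$ by reversing some of the cyclic orders. We get that every subset of the $4g-2$ vertices is the set of negative vertices for asymptotically the same number of maps $\phi$. By Theorem \ref{thm which} it therefore suffices to show that $\pty(\gamma)=(-1)^\nu$, where $\nu$ is the number of negative vertices.

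Round off the corners of $\phi(\partial X)$. As the edges are long, a lift of this curve is a graph over its axis, so the curve is regularly homotopic to $\gamma$. It turns by $\pi/3$ at each of the three corners of a negative vertex, and by $-\pi/3$ at every other corner. It runs over each edge once in each direction. Rotating one of the two tangent lifts by $\pi$ onto the other shows that their sum is homologous to two arcs in fibres, of total rotation zero. Hence
$$\vec\gamma=\frac{\nu\pi-(4g-2-\nu)\pi}{2\pi}\,\mathfrak f=(1-2g+\nu)\,\mathfrak f,$$
and $\pty(\gamma)=(-1)^\nu$. This proves Theorem \ref{thm count}.\qed

\section{Bridges}\label{sec bridges}

Let $\gamma$ be a closed geodesic or a geodesic segment in $\Sigma$. A \emph{bridge} of $\gamma$ is a geodesic segment which leaves $\gamma$ orthogonally to the left and returns to it orthogonally from the left. If a bridge has length $2b$, its two \emph{shadows} are the closed intervals in the domain of $\gamma$ which are centred at its feet and have radius $\sigma$, where
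$$\cosh\sigma=\coth b.$$

\subsection*{Gluing along bridges}

\begin{lem}\label{lem gluing}
Suppose that $\gamma$ bounds an immersed surface and has $K\ge1$ bridges whose $2K$ shadows are pairwise disjoint and of length at least $2$. Let $U$ be the length of the part of $\gamma$ not covered by the shadows. Then for every $\rho\ge2$,
$$2\gimm(\gamma)-1\le K+C\,(e^\rho U+e^{-\rho}K).$$
\end{lem}
\begin{proof}
Consider the funnel to the left of the core of $\langle\gamma\rangle\bs\BH^2$, with Fermi coordinates $(t,r)$. Lift each half of each bridge to the funnel. If the foot is at $t_0$, the line perpendicular to the half-bridge at its far end has equation
$$\tanh r=\tanh b\,\cosh(t-t_0).$$
It cuts off a half-plane lying over the corresponding shadow. Remove these $2K$ half-planes, which are at positive distance from one another.

The two lines belonging to one bridge project to the same geodesic in $\Sigma$, and the remaining surface lies on opposite sides of it. Gluing them, we obtain a complete hyperbolic surface $Y$ with boundary $\gamma$, immersed in $\Sigma$, and with $\chi(Y)=-K$. Its convex core is an immersed filling of $\gamma+c$, where the multicurve $c$ has one term for each end of $Y$.

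The function $r$ is preserved by the gluings. Since $\sigma\ge1$ we have $b<\rho$, so the level set $\{r=\rho\}$ consists of one closed curve around each end. Over a shadow of radius $\sigma$, the removed half-plane meets this level in an interval of radius $\sigma'$, where $\cosh\sigma'=\tanh\rho\,\cosh\sigma$. As $\sigma\ge1$ and $\rho\ge2$, we have $\sigma-\sigma'\le Ce^{-2\rho}$. Therefore
$$\ell(c)\le\cosh\rho\cdot(U+CKe^{-2\rho}).$$
In $\Omega$ we have $[\bar c]=[\gamma]=0$. By Lemmas \ref{lem zero bounds} and \ref{lem complement}, $\bar c$ has an immersed filling of area at most $C\,\ell(c)$. Gluing it to the convex core of $Y$ proves the lemma.
\end{proof}

\subsection*{Finding bridges}
For the rest of this section $L$ is large, and we set
$$\lambda=\log L,\qquad h=\lambda-40\log\lambda,\qquad k=\lceil\lambda^5\rceil,\qquad T=L/k,\qquad\delta=\lambda^{-3}.$$
Define $b$ by $\coth b=\cosh(h/2-\lambda^{-2})$, so that $b$ is comparable to $e^{-h/2}$. Let $\CB\subset G$ be the set of matrices $x$ with $|x_{11}-1|\le\delta$ and $|x_{12}|,|x_{21}|\le\delta b$, and let
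$$J=\begin{pmatrix}\sinh b&\cosh b\\-\cosh b&-\sinh b\end{pmatrix}.$$
This is the rotation by $\pi$ about the point at distance $b$ to the left of $i$.

Let $N$ be the largest even integer with $Nh\le T$. Given a unit vector $v$, put $v_j=va_{(j+1/2)h}$ for $0\le j<N$. We say that $v\in\Gamma\bs G$ is \emph{paired} if all but at most $2N\lambda^{-3}$ of these indices can be grouped into pairs $\{j,j'\}$ with $v_{j'}\in v_j\CB J\CB^{-1}$. Let $m$ be the Haar probability measure on $\Gamma\bs G$.

\begin{lem}\label{lem paired}
The set of vectors which are not paired has measure at most $\lambda^{-7}$.
\end{lem}
\begin{proof}
Using rescaled bump functions in the coordinates $x_{11},x_{12},x_{21}$, choose a smooth probability density on $G$ which is supported in $\CB$, is at most $C\delta^{-3}b^{-2}\le CL\lambda^{-31}$, and has derivatives of each order bounded by a power of $L$. Let $f(v,\cdot)$ be the density with respect to $m$ of its image under $x\mapsto vx$. For fixed $y$, the function $f(\cdot,y)$ has mean $1$ and variance at most $CL\lambda^{-31}$.

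The geodesic flow is exponentially mixing on smooth functions \cite{Ratner}. Hence, for some $c>0$, the covariance of $f(v_j,y)$ and $f(v_{j'},y)$ is at most $L^Ce^{-c|j-j'|h}$. We use this when $|j-j'|$ exceeds a large constant, and the variance bound otherwise. Since $L\le CN\lambda^6$, the sum of $f(v_j,y)$ over the even indices has variance at most $CN^2\lambda^{-25}$, and so does the sum over the odd indices. By Cauchy--Schwarz, the quantity
$$\Delta(v)=\Big\|\sum_{j\text{ even}}f(v_j,\cdot)-\frac N2\Big\|_{L^1(m)}+\Big\|\sum_{j\text{ odd}}f(v_j,\cdot)-\frac N2\Big\|_{L^1(m)}$$
has mean at most $CN\lambda^{-12}$. So $\Delta(v)\le N\lambda^{-3}$ outside a set of measure at most $\lambda^{-7}$.

Take such a $v$. Let $I$ be a set of even indices, $W=\bigcup_{j\in I}v_j\CB$, and $I'$ the set of odd $j'$ for which $v_{j'}\CB$ meets $WJ$. The functions $f(v_j,\cdot)$ with $j\in I$ have all their mass in $W$, and those with odd index outside $I'$ vanish on $WJ$. Since $m(W)=m(WJ)$, we get $|I'|\ge|I|-\Delta(v)$. By Hall's marriage theorem, in its deficiency form, all but $\Delta(v)$ even indices can be matched to odd ones. Thus $v$ is paired.
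\end{proof}

Call a geodesic segment of length $T$ \emph{good} if it has bridges whose shadows are pairwise disjoint, lie in its interior, have length at least $h-1$, and leave at most $10T\lambda^{-3}$ uncovered.

\begin{lem}\label{lem good}
Suppose that $v\in G$ projects to a paired vector. Then every segment of length $T$ in $\BH^2$ whose endpoints are within distance $3$ of those of $va_{[0,T]}$ projects to a good segment.
\end{lem}
\begin{proof}
Move $v$ to the identity. The line containing the second segment then has endpoints $\xi_-,\xi_+$ with $|\xi_-|\le C$ and $|\xi_+|\ge e^T/C$. Let $u$ be its tangent vector given by a multiple of $\left(\begin{smallmatrix}1&\xi_-\\1/\xi_+&1\end{smallmatrix}\right)$, which lies at bounded distance from the start of the segment. Conjugating by $a_t$ shows that $ua_t\in va_t\CB$ for all $t\in[2h,T-2h]$. Discard the boundedly many pairs involving an index outside this range.

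For each remaining pair we have $u_{j'}=u_jM$ in $\Gamma\bs G$, with $M\in\CB^{-1}\CB J\CB^{-1}\CB$. Multiplying out, each entry of $M$ equals the corresponding entry of $J$ times $1+O(\delta)$. Seen from $u_j$, the geodesic through $u_{j'}$ therefore runs from
$$M(0)=-(1+O(\delta))\coth b\qquad\text{to}\qquad M(\infty)=-(1+O(\delta))\tanh b.$$
This line and the imaginary axis each lie to the left of the other. Their common perpendicular has its foot at distance $\frac12|\log(M(0)M(\infty))|=O(\delta)$ from $u_j$, and its length $2b'$ satisfies $\tanh^2b'=M(\infty)/M(0)$. The same computation for $M^{-1}$ locates the other foot.

We thus have a bridge whose shadows have radius $h/2-\lambda^{-2}+O(\delta)$ and are centred within $O(\delta)$ of $u_j$ and $u_{j'}$. As $\delta$ is much smaller than $\lambda^{-2}$, the shadows of all these bridges are disjoint. The uncovered length is at most $2Nh\lambda^{-3}+3N\lambda^{-2}+Ch$, which is less than $10T\lambda^{-3}$.
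\end{proof}

\begin{prop}\label{prop bridges}
With at most $e^LL^{-\log\log L}$ exceptions, every closed geodesic of length at most $L$ has a family of bridges whose shadows are pairwise disjoint, have length at least $h-1$, and leave at most $CL\lambda^{-3}$ uncovered.
\end{prop}
\begin{proof}
Call $x\in\Gamma$ \emph{bad} if some segment of length $T$, with endpoints within $\diam\Sigma$ of $o$ and $xo$, does not project to a good segment. By Lemma \ref{lem good}, every $v\in G$ for which $va_{[0,T]}$ has endpoints within $3$ of those of this segment projects to a vector which is not paired. These $v$ form a set of measure at least $e^{-T}/C$, and each vector in $\Gamma\bs G$ arises in this way from at most $C$ elements $x$. By Lemma \ref{lem paired} there are at most $Ce^T\lambda^{-7}$ bad elements.

Cut a closed geodesic $\gamma$ of length at most $L$ into at most $k$ blocks of length $T$ and a remainder shorter than $T$. Let $s=\lceil\lambda\rceil$. If fewer than $s$ blocks fail to be good, the bridges of the good blocks leave at most $10L\lambda^{-3}+sT\le CL\lambda^{-3}$ uncovered.

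Otherwise, choose $s$ blocks which are not good; there are at most $k^s$ possibilities for their positions. Approximating the endpoints of these blocks by points of $\Gamma o$, we write a conjugate of $\gamma$ as $y_0x_1y_1\cdots x_sy_s$, where the $x_i$ are bad and the $y_i$ correspond to the gaps between the blocks. There are at most $C^{s+1}e^{L-sT}$ choices for the $y_i$. The number of such $\gamma$ is thus at most $(Ck\lambda^{-7})^se^L\le\lambda^{-\lambda}e^L$.
\end{proof}

\section{The genus of a typical geodesic}\label{sec typical}

The lower bound in Theorem \ref{thm typical} comes from a crude count which, unlike the asymptotics in \cite{ES}, is uniform in the genus.

\begin{lem}\label{lem few}
For $1\le g\le L$, at most $(CL/g)^{24g}g^{2g}e^{L/2}$ closed geodesics of length at most $L$ have commutator length at most $g$.
\end{lem}
\begin{proof}
Let $\gamma$ be such a geodesic. By \cite[\S5]{ES} there is a hyperbolic surface $S$ of genus at most $g$ with connected geodesic boundary, and a $1$-Lipschitz map $S\to\Sigma$ under which $\partial S$ parametrizes $\gamma$ by arc length. The cut locus of $\partial S$ is a spine of $S$ with at most $6g-3$ geodesic edges \cite{BE}. For $t\in\partial S$ let $r(t)$ be the distance to the cut locus along the normal at $t$. Since $\int\sinh r(t)\,dt=\area(S)$, the set where $r>1$ has length at most $Cg$.

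On each edge of the cut locus, the points within distance $1$ of $\partial S$ form a segment. This segment faces two intervals of $\partial S$ of equal length, which bound a band whose other two sides have length at most $2$. We obtain $K\le6g-3$ pairs of intervals with disjoint interiors, covering all but $Cg$ of $\partial S$. As the bands are embedded in $S$, the pairing is a chord diagram of genus at most $g$.

Let $e_j(K)$ be the number of chord diagrams of genus $j$ with $K$ chords. The Harer--Zagier recursion \cite{HZ} implies that $e_j(K)\le4e_j(K-1)+4K^2e_{j-1}(K-2)$, so by induction $e_j(K)\le8^KK^{2j}$ for $K\ge1$. There are thus at most $C^gg^{2g}$ possible diagrams.

The paired intervals and the gaps between them cut $\gamma$ into at most $24g$ pieces, and there are at most $(CL/g)^{24g}$ choices for the integer parts of their lengths. Approximating the cut points by points of $\Gamma o$, we write a conjugate of $\gamma$ as a product of one element of $\Gamma$ for each piece. For a piece of length $t$ there are at most $Ce^t$ choices. For the second interval of a pair there are at most $C$ choices once the first is known. The gaps and the first intervals have total length at most $L/2+Cg$, and the lemma follows.
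\end{proof}

\begin{proof}[Proof of Theorem \ref{thm typical}]
By Theorem \ref{thm count}, $|\BFI(L)|\ge e^LL^{-g_\Sigma-2}$ for large $L$. Write $\lambda=\log L$ and let $g$ be the integer part of $(1-A\log\lambda/\lambda)L/(4\lambda)$. The logarithm of the bound in Lemma \ref{lem few} is at most
$$\frac L2+2g\lambda+Cg\log\lambda\le L-\Big(\frac A2-C\Big)\frac{L\log\lambda}\lambda.$$
If $A$ is large, the geodesics with $\cl(\gamma)\le g$ are therefore a vanishing proportion of $\BFI(L)$. This gives the lower bound.

The exceptions in Proposition \ref{prop bridges}, and the geodesics shorter than $L/2$, are also a vanishing proportion. Every other $\gamma\in\BFI(L)$ satisfies the hypotheses of Lemma \ref{lem gluing} with $K\le L/(2h-2)$ and $U\le CL\lambda^{-3}$. Taking $\rho=\log\lambda$ we get
$$2\gimm(\gamma)-1\le\frac L{2(\lambda-40\log\lambda-1)}+\frac{CL}{\lambda^2},$$
which is the upper bound.
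\end{proof}

\section{Stability in permutations}\label{sec stable}

In this section we prove Theorem \ref{thm stable}, taking $\Sigma$ to have genus $g$. Let $F$ be the free group on $a_1,b_1,\dots,a_g,b_g$ and let $r=[a_1,b_1]\cdots[a_g,b_g]$. An \emph{$F$-set} is a finite set with an action of $F$. Its \emph{defect} is the number of points moved by $r$, so that $\Gamma$-sets are the $F$-sets of defect $0$.

We write $d(X,X')\le k$ if the labelled Schreier graphs of $X$ and $X'$ become isomorphic after deleting at most $k$ vertices from each. This satisfies the triangle inequality, and forces $|X|$ and $|X'|$ to differ by at most $k$. If $|X|=|X'|$, it gives a bijection under which the two actions of each generator differ on at most $2k$ points. In this language, flexible stability reads as follows.

\begin{thm}[{\cite[Theorem 1.1 and the rate stated after it]{LLM}}]\label{thm flexible}
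If $0<\beta\le\frac12$ and $X$ is an $F$-set of defect at most $\beta|X|$, then there is a $\Gamma$-set $X'$ with $d(X,X')\le C\beta\log(1/\beta)\,|X|$.
\end{thm}

Choose distinct points $x_0,*\in\Sigma$, and identify $F$ with $\pi_1(\Sigma\setminus\{*\},x_0)$ so that $r$ is a loop around $*$. If $Y\to\Sigma$ is a finite cover, possibly disconnected and branched over $*$, then its fibre over $x_0$ is an $F$-set. The defect is the sum of the local degrees at the branch points, and $\Gamma$-sets correspond to unbranched covers.

\subsection*{Removing triangles}
The next lemma is the main step. It removes a definite proportion of the sheets of a cover, at the price of a defect which can be far smaller than the number of sheets removed.

\begin{lem}\label{lem triangles}
For all $T\ge1$ and $0<\theta<\frac14$ there is $n_0$ with the following property. Let $X$ be a $\Gamma$-set with $n\ge n_0$ points, and let $V\subset X$ be such that every point of $X$ is within distance $2T$ of $V$ in the Schreier graph. Then there is an $F$-set $X'$ of defect at most $|V|$ with
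$$(1-2\theta)n\le|X'|\le(1-\theta)n\qquad\text{and}\qquad d(X,X')\le CT\theta n.$$
\end{lem}
\begin{proof}
Let $Y\to\Sigma$ be the cover with fibre $X$. Moving along a fixed path from $x_0$ to $*$, regard $V$ as a subset of the fibre over $*$. Every point of $Y$ is within distance $CT$ of $V$. The Delaunay decomposition of $Y$ with vertex set $V$ therefore consists of convex polygons whose lifts to $\BH^2$ are inscribed in circles of radius at most $CT$. Adding diagonals we get a geodesic triangulation of $Y$ with vertex set $V$ and with edges of length at most $CT$. It has $2|V|-2\chi(Y)\le Cn$ triangles.

Orient the sides of each triangle as its boundary. Each side projects to an oriented geodesic loop based at $*$, which we call its \emph{label}. The \emph{type} of a triangle is the cyclic triple of the labels of its sides. Labels and types range over finite sets depending only on $T$. Call a family of triangles \emph{balanced} if every label occurs among its sides as often as the reversed label.

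Being balanced is a system of homogeneous linear equations, with integer coefficients, on the numbers of triangles of each type. By Gordan's lemma its non-negative integer solutions form a finitely generated monoid. The family of all triangles of $Y$ is balanced, so it can be partitioned into balanced families whose sizes are bounded in terms of $T$.

List these families in decreasing order of the average area of their triangles. Let $\CD$ be the union of the first few, stopping as soon as $\area(\CD)\ge\theta\area(Y)$. If $n_0$ is large then $\area(\CD)\le2\theta\area(Y)$. The average area of a triangle in $\CD$ is at least the overall average, so $\CD$ consists of at most $C\theta n$ triangles.

Discard the triangles in $\CD$, keeping all gluings between the other triangles. The remaining family is balanced, so its free sides can be grouped into pairs with reversed labels. Glue each pair by the isometry compatible with the projection to $\Sigma$. We obtain a closed oriented surface $Y'$ with a map to $\Sigma$. Each triangle lies to the left of its sides, so this map is a local isometry along the new edges as well as the old ones. It is therefore a cover, branched at most at the vertices. Let $X'$ be its fibre over $x_0$.

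The degree of $Y'$ is $(\area(Y)-\area(\CD))/\area(\Sigma)$, which gives the bounds on $|X'|$. The angles of all the triangles of $Y$ add up to $2\pi|V|$. Hence the local degrees at the vertices of $Y'$ add up to at most $|V|$, and this bounds the defect.

Finally, the complement in $Y$ of the closed triangles of $\CD$ is also an open subset of $Y'$. Let $X_0$ be the set of points of $X$ from which the lifts of all generators stay in this open set. The Schreier graphs of $X$ and $X'$ induce the same graph on $X_0$. Every other point of $X$ is within distance $C$ of a triangle in $\CD$. A bounded neighbourhood of such a triangle has area at most $CT$, so it contains at most $CT$ points of $X$. Thus $|X'\setminus X_0|\le|X\setminus X_0|\le CT\theta n$.
\end{proof}

\subsection*{Removing sheets}

\begin{prop}\label{prop shrink}
For every $\epsilon>0$ there are $\tau>0$ and $n_0$ such that, for every $\Gamma$-set $X$ with $n\ge n_0$ points, there is a $\Gamma$-set $X''$ with $|X''|\le(1-\tau)n$ and $d(X,X'')\le\epsilon n$.
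\end{prop}
\begin{proof}
Let $\eta>0$ be small in terms of $\epsilon$, and put $\Lambda=\log(1/\eta)$ and $T=\lceil\Lambda^3\rceil$. We take $\tau=\eta^2/2$, and assume that $n$ is large in terms of $\eta$. Let $E\subset X$ be the set of points whose ball of radius $T$ in the Schreier graph has at most $1/\eta$ points.

\medskip
\noindent\emph{Case 1: $|E|<\eta n$.} Choose a maximal set of points outside $E$ whose balls of radius $T$ are pairwise disjoint. It has at most $\eta n$ elements. Its union $V$ with $E$ has at most $2\eta n$ elements, and every point is within distance $2T$ of $V$. Lemma \ref{lem triangles}, with $\theta=\sqrt\eta$, gives an $F$-set $X'$ of defect at most $2\eta n\le4\eta|X'|$. Theorem \ref{thm flexible} then gives a $\Gamma$-set $X''$ with
$$d(X',X'')\le C\eta\Lambda n\le\tfrac12\sqrt\eta\,n.$$
Hence $|X''|\le(1-\frac12\sqrt\eta)n$ and $d(X,X'')\le CT\sqrt\eta\,n\le\epsilon n$.

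\medskip
\noindent\emph{Case 2: $|E|\ge\eta n$.} Choose $E_0\subset E$ with $\lceil\eta^2n\rceil$ points, and let $E_j$ be its $j$-neighbourhood. Then $|E_T|\le|E_0|/\eta\le2\eta n$. So for some $j<T$ we have $|E_{j+1}|\le\eta^{-1/T}|E_j|$, and hence
$$|E_{j+1}\setminus E_j|\le2\Lambda^{-2}|E_j|.$$
Delete $E_j$ from $X$, and extend the partial action of each generator arbitrarily to a permutation. This gives an $F$-set $X'$ with $d(X,X')\le2\eta n$. The new edges have their endpoints in $E_{j+1}\setminus E_j$, and a point is fixed by $r$ unless the path labelled $r$ starting from it uses a new edge. The defect is therefore at most $\beta|X'|$, where $\beta=C\Lambda^{-2}|E_j|/n$.

Since $\beta\ge\eta^3$, Theorem \ref{thm flexible} gives a $\Gamma$-set $X''$ with
$$d(X',X'')\le C\Lambda^{-1}|E_j|\le\tfrac12|E_j|.$$
Hence $|X''|\le n-\frac12|E_j|\le(1-\tau)n$ and $d(X,X'')\le3\eta n\le\epsilon n$.
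\end{proof}

We can now prove Theorem \ref{thm stable}, which we restate in the language of this section.

\begin{named}{Theorem \ref{thm stable}}
For every $\epsilon>0$ there is $\delta>0$ such that, for every $F$-set $X$ of defect at most $\delta|X|$, there is a $\Gamma$-set $X'$ with $|X'|=|X|$ and $d(X,X')\le\epsilon|X|$.
\end{named}
\begin{proof}
Let $\tau$ and $n_0$ be given by Proposition \ref{prop shrink} for $\epsilon/6$. Decreasing $\tau$ if necessary, assume that $\tau\le\min\{\epsilon/6,1/2\}$. Choose $\delta<1/(2n_0)$ so small that the factor $C\delta\log(1/\delta)$ in Theorem \ref{thm flexible} is at most $\tau$.

Let $n=|X|$. If $n\le2n_0$, the defect is less than $1$ and $X$ is already a $\Gamma$-set. Otherwise Theorem \ref{thm flexible} gives a $\Gamma$-set $X_1$ with $d(X,X_1)\le\tau n$, and in particular $n_0\le|X_1|\le(1+\tau)n$. Proposition \ref{prop shrink} then gives a $\Gamma$-set $X_2$ with
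$$|X_2|\le(1-\tau)(1+\tau)n\le n\qquad\text{and}\qquad d(X,X_2)\le\tau n+\tfrac\epsilon6|X_1|\le\tfrac\epsilon2n.$$
Adding to $X_2$ at most $\frac\epsilon2n$ fixed points, we obtain the required $X'$.
\end{proof}

\section{Comments}\label{sec comments}

\subsection*{Does $\Sigma$ have to be closed?}
For Theorem \ref{thm which} it does. In a punctured surface a homologically trivial geodesic bounds a unique compactly supported $2$-chain, and it can only bound an immersed surface if that chain is non-negative. So if a simple geodesic $\gamma$ bounds a compact subsurface on its left, then $\bar\gamma$ satisfies (3) but not (1). Theorem \ref{thm stable} has no content for punctured surfaces, since their groups are free.

\subsection*{How does $\delta$ depend on $\epsilon$?}
Our proof of Theorem \ref{thm stable} gives a poor rate, because the threshold $n_0$ comes from Gordan's lemma. We do not know whether the rate $\delta\log(1/\delta)$ of Theorem \ref{thm flexible} can be achieved without adding points.

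\end{document}
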